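\documentclass[a4paper,sumlimits,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bmo}{\mathrm{BMO}}
\newcommand{\dint}{\mathscr D}
\newcommand{\one}{\mathbf 1}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\bfpar}[1]{\smallskip\noindent\textbf{#1.}}
\DeclareMathOperator{\cond}{\mathbb E}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Bi--parameter BMO fails the BAP]{Bi--parameter BMO fails the bounded approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $\bmo(\bmo)$ be the dual of the bi--parameter Hardy space $H^1(H^1)$.
  We show that $\bmo(\bmo)$ and the direct sum $\big(\sum_m \bmo_m(\bmo_m)\big)_\infty$ fail the bounded approximation property, even if weakly compact operators are admitted in place of operators of finite rank.
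  The proof produces a sequence of Haar block bases of one fixed length, none of which is the image of the others under an operator of moderate norm.
  In particular, for $d\geq 2$ the Hardy space $H^1(\mathbb T^d)$ fails the uniform approximation property, and the product $\bmo$ space of Chang and Fefferman fails the bounded approximation property.
  Thus the approximation theorem of P.~W.~Jones does not extend beyond one parameter.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent
We write $\dint$ for the family of dyadic subintervals of $[0,1)$, and $\dint^m$ for those of length at least $2^{-m}$.
The Haar function $h_I$ takes the values $1$ and $-1$ on the left and the right half of $I\in\dint$, and it vanishes off $I$.
For a dyadic rectangle $R=I\times J$ we put $h_R(x,y)=h_I(x)h_J(y)$.
Completing the span of these functions in the norm
\begin{equation}\label{eq:norm}
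  \Big\|\sum_R a_Rh_R\Big\|_{H^1(H^1)}
  = \int_{[0,1)^2}\Big(\sum_R|a_R|^2\one_R\Big)^{1/2}
\end{equation}
gives the \emph{bi--parameter Hardy space} $H^1(H^1)$.
This is the case $p=q=1$ of the mixed norm Hardy spaces $H^p(H^q)$, where the square function is measured in $L^p(L^q)$.
The span of the $h_R$ with $R\in\dint^m\times\dint^m$ is denoted by $H^1_m(H^1_m)$.
We define
\begin{equation*}
  \bmo(\bmo)=H^1(H^1)^*
  \qquad\text{and}\qquad
  \bmo_m(\bmo_m)=H^1_m(H^1_m)^*,
\end{equation*}
and we always use the dual norm.
Scalars may be real or complex, and $\langle\cdot,\cdot\rangle$ is bilinear.

A Banach space $X$ has the \emph{approximation property} if its identity can be approximated by finite rank operators, uniformly on each compact set.
It has the \emph{bounded approximation property} (BAP) if these operators can be chosen with norm at most some fixed $\lambda$.
It has the \emph{uniform approximation property} (UAP) if there are a number $\lambda$ and a function $k$ such that every $n$--dimensional subspace is fixed pointwise by an operator of norm at most $\lambda$ and rank at most $k(n)$.

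We will use the following standard facts.
General references are~\cite{casazza,mueller:2005}.
\begin{itemize}
\item The functions $h_R$ form a $1$--unconditional basis of $H^1(H^1)$, and $\|h_R\|_{H^1(H^1)}=|R|$.
  We identify $g\in\bmo(\bmo)$ with the formal series $\sum g_Rh_R$, where $g_R=\langle g,h_R\rangle/|R|$.
  Thus $|g_R|\leq\|g\|$.

\item Rescaled copies of the spaces $H^1_m(H^1_m)$, placed in disjoint dyadic squares, span a $1$--complemented isometric copy of their $\ell^1$ sum in $H^1(H^1)$.
  Hence $\big(\sum_m\bmo_m(\bmo_m)\big)_\infty$ is isometric to a $1$--complemented subspace of $\bmo(\bmo)$.

\item The Hardy space $H^1(\mathbb T^2)$ of analytic functions on the bidisc is isomorphic to $H^1(H^1)$, see~\cite{maurey}.

\item The UAP implies the BAP, and both pass to complemented subspaces.
  If $X$ has the UAP, then so does $X^*$, see~\cite{heinrich:diss,heinrich}.

\item An operator defined on $\ell^\infty$ which is not weakly compact is an isomorphism on some subspace isomorphic to $\ell^\infty$, see~\cite{rosenthal}.
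\end{itemize}

Our main objects are $\bmo(\bmo)$ and the sum $\big(\sum_m\bmo_m(\bmo_m)\big)_\infty$.
Their factorization theory is the same as in one parameter.
The spaces $H^1(H^1)$ and $\bmo(\bmo)$ are primary~\cite{mueller:1994,lechner:mueller}, and Lechner~\cite{lechner} proved that the sums $\big(\sum_mH^p_m(H^q_m)\big)_r$ and $\big(\sum_mH^p_m(H^q_m)^*\big)_r$ are primary for all $1\leq p,q<\infty$ and $1\leq r\leq\infty$.
These results rest on block bases of the Haar system which are the ranges of bounded projections.
In one parameter, projections of this kind go back to Jones~\cite{jones}, who used them to prove that $H^1$ and $\bmo$ have the UAP.
This leads to the question whether Jones's theorem also holds in two parameters.
We answer it in the negative.

\section{Main results}\label{sec:results}

\noindent
This section contains the statements of Theorem~\ref{thm:bap} and Theorem~\ref{thm:uap} and an outline of the method.
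Both are proved in Section~\ref{sec:sums}.

\begin{thm}\label{thm:bap}
  Let $X$ denote $\bmo(\bmo)$ or $\big(\sum_m\bmo_m(\bmo_m)\big)_\infty$.
  For every $\lambda\geq1$ there are finitely many vectors $g_1,\dots,g_n$ in the unit ball of $X$ with the following property.
  Every operator $T:X\to X$ satisfying
  \begin{equation}\label{eq:fix}
    \|T\|\leq\lambda
    \qquad\text{and}\qquad
    \|Tg_i-g_i\|\leq\tfrac14,\quad 1\leq i\leq n,
  \end{equation}
  is an isomorphism on a subspace isomorphic to $\ell^\infty$.
  In particular, $T$ is not weakly compact, its range is not separable, and $X$ fails the bounded approximation property.
  One can take $n\leq\exp\exp(C\lambda)$, where $C$ is an absolute constant.
\end{thm}

The earlier results on this scale of spaces that we know of are positive.
The following spaces have the UAP:
\begin{itemize}
\item $L^p$ for $1\leq p\leq\infty$, see~\cite{pelczynski:rosenthal}.
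\item $L^p(L^q)$, and therefore $H^p(H^q)$, for $1<p,q<\infty$, see~\cite{heinrich:diss,heinrich}.
\item $H^1$ and $\bmo$ in one parameter, see~\cite{jones} and~\cite{mueller:2005}.
\end{itemize}
On the negative side, Szankowski constructed a Banach lattice without the approximation property~\cite{szankowski:lattice} and showed that $B(\ell^2)$ fails it~\cite{szankowski:BH}.
Recently, Ma~\cite{ma} built a dual space with the approximation property and without the BAP from spaces isomorphic to $\ell^1$.
Our obstruction is of the latter kind, since for each $\lambda$ it lives on a subspace isomorphic to $\ell^\infty$ (Remark~\ref{rem:ap}).
We do not decide whether $\bmo(\bmo)$ has the unbounded approximation property.

The proof of Theorem~\ref{thm:bap} has three steps:
\begin{itemize}
\item We isolate conditions under which an operator must be small, on average, along a chain of partitions of the square into dyadic rectangles (Theorem~\ref{thm:chain}).

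\item We solve a local problem (Theorem~\ref{thm:local}).
  For each $K$ we construct block bases $(b^N_i)_{i=1}^n$, $N\in\mathbb N$, with $n$ independent of $N$, such that an operator which produces one of them from all the others has norm at least $K/4$.

\item We glue these block bases together in an $\ell^\infty$ sum.
\end{itemize}
The block bases encode a hierarchy of random records, in which each level consists of fingerprints of the next finer level.
Two families of chains force an operator to copy level after level, and no two hierarchies of different depth allow this.
The two families run in different directions, and this is where both parameters are needed.

Comparing traces goes back to Enflo~\cite{enflo} and Szankowski, and the passage to $\ell^\infty$ sums of finite dimensional spaces goes back to Bourgain~\cite{bourgain:1983}.
Polynomial fingerprints are a standard tool in randomized algorithms~\cite[Chapter~7]{motwani:raghavan}.
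The regress through the levels is akin to the non--standard filtrations of Vershik and Tsirelson, see~\cite{emery:schachermayer}.

The next theorem collects the consequences for Hardy spaces and for the classical spaces on the torus.

\begin{thm}\label{thm:uap}
  The spaces $H^1(H^1)$ and $\big(\sum_mH^1_m(H^1_m)\big)_r$, $1\leq r\leq\infty$, fail the uniform approximation property.
  For every $d\geq2$, the Hardy space $H^1(\mathbb T^d)$ of the polydisc fails the uniform approximation property.
  Its dual and the product $\bmo$ space of Chang and Fefferman~\cite{chang:fefferman} on $\mathbb T^d$ fail the bounded approximation property.
\end{thm}

Together with Jones's theorem, this gives a new proof of Bourgain's result~\cite{bourgain:1982} that $H^1(\mathbb T)$ and $H^1(\mathbb T^2)$ are not isomorphic.

\section{The chain conditions}\label{sec:chain}

\noindent
In Section~\ref{subsec:statement} we introduce layers and the chain conditions (C1)--(C3).
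In Section~\ref{subsec:implication} we derive from them an estimate for arbitrary operators.

\subsection{Statement of the chain conditions}\label{subsec:statement}\hfill

\noindent
A \emph{layer} is a partition $\mathscr Z$ of the unit square into finitely many dyadic rectangles.
A function is \emph{$\mathscr Z$--measurable} if it is constant on each of them.
For a Haar series $f=\sum f_Rh_R$ we put
\begin{equation*}
  r_{\mathscr Z}=\sum_{R\in\mathscr Z}h_R
  \qquad\text{and}\qquad
  f_{\mathscr Z}=\sum_{R\in\mathscr Z}f_R\one_R.
\end{equation*}
If $c$ is $\mathscr Z$--measurable, then $\langle c\,r_{\mathscr Z},f\rangle=\int c\,f_{\mathscr Z}$.
Since $|f_{\mathscr Z}|$ is dominated by the square function of $f$, we have
\begin{equation}\label{eq:layer}
  \|c\,r_{\mathscr Z}\|_{\bmo(\bmo)}\leq\|c\|_\infty
  \qquad\text{and}\qquad
  \|g_{\mathscr Z}\|_\infty\leq\|g\|_{\bmo(\bmo)}.
\end{equation}
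The same holds in $\bmo_m(\bmo_m)$ if $\mathscr Z\subset\dint^m\times\dint^m$.

Let $(m_N)_{N\in\mathbb N}$ be an increasing sequence of integers and $X_N=\bmo_{m_N}(\bmo_{m_N})$.
We think of $X_N$ as living on its own copy $\Omega_N$ of the unit square.
Fix $N'\in\mathbb N$ and an operator
\begin{equation}\label{eq:T}
  T:\Big(\sum_{N\neq N'}X_N\Big)_\infty\to X_{N'}.
\end{equation}
Let $\Omega$ be the disjoint union of the squares $\Omega_N$, $N\neq N'$, and let $\Omega'=\Omega_{N'}$.
Points of $\Omega$ are called $z$ and points of $\Omega'$ are called $w$.

A \emph{coloured layer} $Z$ consists of a layer contained in $\dint^{m_N}\times\dint^{m_N}$ on every square $\Omega_N$, together with a \emph{colouring} $\kappa_Z$.
This is a function from $\Omega\cup\Omega'$ to a finite set which is constant on each rectangle of these layers.
The symbols $r_Z$ and $g_Z$ refer to the layers of $Z$.
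We put
\begin{equation*}
  e_Z(z,w)=\begin{cases}1&\text{if }\kappa_Z(z)=\kappa_Z(w),\\0&\text{otherwise.}\end{cases}
\end{equation*}
For a bounded function $\varphi$ on $\Omega\times\Omega'$ which is $Z$--measurable in each variable, define
\begin{equation}\label{eq:Lambda}
  \Lambda_Z(\varphi)=\int_{\Omega'}\big[T\big(\varphi(\cdot,w)\,r_Z\big)\big]_Z(w)\dif w.
\end{equation}
This is linear in $\varphi$, and~\eqref{eq:layer} gives
\begin{equation}\label{eq:Lambda-bound}
  |\Lambda_Z(\varphi)|\leq\|T\|\,\|\varphi\|_\infty.
\end{equation}

Let $Z_1,\dots,Z_M$ be coloured layers, and let $\varphi_1,\dots,\varphi_M:\Omega\times\Omega'\to[0,1]$.
We say that they satisfy the \emph{chain conditions} if the following hold.
\begin{enumerate}[\quad(C1)]
\item On each square, no rectangle belongs to two of the layers $Z_i$, and $Z_i$ refines $Z_{i-1}$ for $i\geq2$.
\item Each $\varphi_i(\cdot,w)$ is $Z_i$--measurable.
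  There is a layer $\mathscr Q$ of $\Omega'$, refined by $Z_1$, such that each $\varphi_i(z,\cdot)$ is $\mathscr Q$--measurable.
\item For $i\geq2$ and $w\in\Omega'$, the mean of $\varphi_i(\cdot,w)$ over each rectangle of $Z_{i-1}$ in $\Omega$ is at most $1/M$.
\end{enumerate}

\subsection{Implications from the chain conditions}\label{subsec:implication}\hfill

\noindent
Condition (C2) lets us test $T$ against a single atom of $H^1(H^1)$, while (C3) is a Carleson condition.

\begin{thm}\label{thm:chain}
  If $(Z_i,\varphi_i)_{i=1}^M$ satisfies the chain conditions, then
  \begin{equation*}
    \frac1M\sum_{i=1}^M\big|\Lambda_{Z_i}(e_{Z_i}\varphi_i)\big|\leq\frac{2\|T\|}{\sqrt M}.
  \end{equation*}
\end{thm}

\begin{proof}
  Choose scalars $\theta_i$ of modulus $1$ with $\theta_i\Lambda_{Z_i}(e_{Z_i}\varphi_i)\geq0$.
  Let $\varepsilon(i,\gamma)$ be independent random signs, one for each index $i$ and each colour $\gamma$.
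  For $Q\in\mathscr Q$ pick $w_Q\in Q$ and define
  \begin{align*}
    c_Q&=\sum_{i=1}^M\theta_i\,\varepsilon(i,\kappa_{Z_i})\,\varphi_i(\cdot,w_Q)\,r_{Z_i}&&\text{on }\Omega,\\
    u_Q&=\one_Q\sum_{i=1}^M\varepsilon(i,\kappa_{Z_i})\,r_{Z_i}&&\text{on }\Omega'.
  \end{align*}
  By (C1) and (C2), the square function of $u_Q$ is $\sqrt M\,\one_Q$, so
  \begin{equation}\label{eq:atom}
    \|u_Q\|_{H^1(H^1)}=\sqrt M\,|Q|.
  \end{equation}

  Next we show that $\|c_Q\|\leq2$, by the usual martingale argument.
  Fix $N\neq N'$ and $f\in H^1_{m_N}(H^1_{m_N})$.
  Put $f_0^*=0$ and $f_j^*=\max_{i\leq j}|f_{Z_i}|$.
  The function $f_j^*-f_{j-1}^*$ is non--negative and $Z_j$--measurable.
  By (C1) and (C3), the mean of $\sum_{i\geq j}\varphi_i(\cdot,w_Q)$ over any rectangle of $Z_j$ is at most $2$.
  Hence the pairing of $f$ with the $N$th coordinate of $c_Q$ is at most
  \begin{equation*}
    \int\sum_{i}\varphi_i(\cdot,w_Q)f_i^*
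    =\sum_j\int(f_j^*-f_{j-1}^*)\sum_{i\geq j}\varphi_i(\cdot,w_Q)
    \leq2\int f_M^*\leq2\|f\|_{H^1(H^1)}
  \end{equation*}
  in absolute value.

  Finally, we average $\langle Tc_Q,u_Q\rangle$ over the signs.
  Only the terms with equal index and equal colour survive.
  Since $\varphi_i(\cdot,w)=\varphi_i(\cdot,w_Q)$ for $w\in Q$, we get
  \begin{equation*}
    \cond_\varepsilon\langle Tc_Q,u_Q\rangle
    =\sum_{i=1}^M\theta_i\int_Q\big[T\big(e_{Z_i}(\cdot,w)\varphi_i(\cdot,w)\,r_{Z_i}\big)\big]_{Z_i}(w)\dif w.
  \end{equation*}
  The left hand side has modulus at most $2\sqrt M\,|Q|\,\|T\|$.
  Summing over $Q\in\mathscr Q$ completes the proof.
\end{proof}

\section{Local results}\label{sec:local}

\noindent
In this section we construct the block bases and prove that they cannot be mapped onto one another (Theorem~\ref{thm:local}).
Throughout, $K\in\mathbb N$ is fixed and
\begin{equation}\label{eq:parameters}
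  M=16^{K+1},\qquad L=4M,\qquad D=KM.
\end{equation}

\subsection{A combinatorial lemma}\label{subsec:combinatorial}\hfill

\noindent
A \emph{cell of level $n$} is an interval $[iL^{-n},(i+1)L^{-n})\subset[0,1)$.
The cell of level $n$ containing $t$ is denoted by $C_n(t)$.
Let $F_n$ be the field with $L^{4n}$ elements, which we label by the strings of $4n\log_2L$ binary digits.

An \emph{array of depth $N$} is a family $\xi=(\xi_C)$, where $C$ runs through the cells of levels $n=1,\dots,N$ and $\xi_C\in F_n$.
We call $\xi_C$ the \emph{seed} of $C$, and we say that it \emph{precedes} a point $t$ if $\sup C\leq t$.
A \emph{position of depth $N$} is the midpoint of a cell of level $N$.
Arrays and positions carry the uniform distribution.

Given an array $\xi$ of depth $N$, we attach to each cell $C$ of level $n$ a polynomial $P^\xi_C$ over $F_n$ and the \emph{record}
\begin{equation*}
  \rho_C(\xi)=\big(\xi_C,P_C^\xi(\xi_C)\big)\in F_n\times F_n.
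\end{equation*}
This is done by downward induction on $n$.
If $n=N$, we put $P_C^\xi=0$.
If $n<N$, we write out the records of the cells of level $n+1$ to the left of $C$, from left to right, as one binary string $a_0\dots a_{p-1}$, and we put
\begin{equation*}
  P^\xi_C(u)=a_0+a_1u+\dots+a_{p-1}u^{p-1}+u^p.
\end{equation*}
This polynomial is not zero, and it determines the string.
As $L\geq2^{10}$, its degree satisfies
\begin{equation}\label{eq:degree}
  p\leq8(n+1)L^{n+1}\log_2L\leq L^{3n}.
\end{equation}
By induction, $P^\xi_C$ depends only on seeds of cells lying to the left of $C$.
The \emph{colour} $\kappa(\xi)$ is the list of the records of level $1$.
It lies in a set with $L^{8L}$ elements which does not depend on $N$.

\begin{lem}\label{lem:comb}
  Let $N\neq N'$.
  There are $\{0,1\}$--valued functions $\alpha(\xi,\xi',t)$ and $\beta(\xi,\xi',t)$ of an array $\xi$ of depth $N$, an array $\xi'$ of depth $N'$ and a position $t$ of depth $N$, with the following properties.
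  \begin{enumerate}[(i)]
  \item For fixed $\xi$ and $\xi'$, the mean of $\alpha$ over $t$ is at most $1/(2M)$.
  \item For fixed $t$, the function $\beta$ depends on $\xi'$ only through the seeds which precede $t$.
  \item Fix $t$, $\xi'$ and the seeds of $\xi$ which precede $t$.
    Then the mean of $\beta$ over the remaining seeds of $\xi$ is at most $1/(2M)$.
  \item If $\kappa(\xi)=\kappa(\xi')$, then $\alpha(\xi,\xi',t)=1$ or $\beta(\xi,\xi',t)=1$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $\nu=\min(N,N')$.
  We put $\alpha=1$ if, for some $1\leq n<\nu$, the records of $\xi$ and $\xi'$ differ at some cell of level $n+1$, and the leftmost such cell is contained in $C_n(t)$.
  We put $\beta=1$ if, for some $1\leq n\leq\nu$, the cell $C=C_n(t)$ satisfies
  \begin{equation}\label{eq:collision}
    P_C^\xi\neq P_C^{\xi'}
    \qquad\text{and}\qquad
    P_C^\xi(\xi_C)=P_C^{\xi'}(\xi_C).
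  \end{equation}
  In all other cases the value is $0$.

  In the definition of $\alpha$, each $n$ accounts for a proportion at most $L^{-n}$ of the positions.
  Since $\sum_{n\geq1}L^{-n}\leq1/(2M)$, this proves~(i).
  The two polynomials in~\eqref{eq:collision} depend only on seeds which precede $t$, which proves~(ii).
  The seed $\xi_C$ does not precede $t$.
  By~\eqref{eq:degree}, two different polynomials of ours agree at no more than $L^{3n}$ of the $L^{4n}$ points of $F_n$.
  Hence~\eqref{eq:collision} has conditional probability at most $L^{-n}$, and~(iii) follows.

  For~(iv), suppose that $\kappa(\xi)=\kappa(\xi')$ and $\alpha=\beta=0$.
  We claim that for $1\leq n\leq\nu$ the records of $\xi$ and $\xi'$ agree at all cells of level $n$ inside or to the left of $C_{n-1}(t)$.
  For $n=1$ this is the equality of the colours.
  Suppose that the claim holds for $n$, and let $C=C_n(t)$.
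  Then $\rho_C(\xi)=\rho_C(\xi')$, so the equality in~\eqref{eq:collision} holds.
  Since $\beta=0$, we obtain
  \begin{equation}\label{eq:equal}
    P_C^\xi=P_C^{\xi'}.
  \end{equation}
  If $n<\nu$, this means that the records of level $n+1$ agree to the left of $C$.
  Since $\alpha=0$, they agree inside $C$ as well, which is the claim for $n+1$.
  So the claim, and with it~\eqref{eq:equal}, holds for $n=\nu$.
  But at level $\nu$ exactly one of the two polynomials is zero, because $N\neq N'$.
  This is a contradiction.
\end{proof}

\subsection{Construction of the block bases}\label{subsec:construction}\hfill

\noindent
Fix $N$.
The binary digits of $x$ and $y$ are independent random bits on $\Omega_N$.
We store arrays of depth $N$ in the digits of $x$, and positions of depth $N$ in the digits of $y$.

\bfpar{The variable $x$}
A \emph{window of height $0$} is a single digit.
A \emph{window of height $h\geq1$} is a block of consecutive digits made of two successive parts, its \emph{sides} $0$ and $1$.
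Each side is laid out as follows.
We run through the positions $t$ from left to right.
For each of them we put down a window of height $h-1$, the \emph{subwindow at $t$}, followed by the digits of the seeds of all cells which have the same right endpoint as $C_N(t)$.
Thus each side stores one array, and
\begin{equation}\label{eq:window}
  \begin{gathered}
    \text{the seeds of this array stored before the subwindow at $t$}\\
    \text{are exactly those which precede $t$; the others are stored after it.}
  \end{gathered}
\end{equation}
Every subwindow is followed by a seed, so different windows end at different digits.
The first digits of $x$ form one window $W_\emptyset$ of height $D$.

For a position $t$ we put $t^0=t$ and $t^1=1-t$, which is again a position.
For a window $W$ and $j\in\{0,1\}$, let $W[t,j]$ be the subwindow at $t^j$ on side $j$ of $W$.

\bfpar{The variable $y$}
Consider the words $v$ of lengths $|v|=1,\dots,D$ over the alphabet $\{1,\dots,M\}$.
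Order them lexicographically, each word coming before its extensions.
In this order, give each word a block of $N\log_2L$ consecutive digits of $y$.
The block encodes a position $t_v=t_v(y)$, which we call a \emph{mark}.
Let $\tau(v)$ be the index of the last digit of this block, with $\tau(\emptyset)=0$.
Let $\bar\tau(v)$ be the maximum of $\tau$ over $v$ and all its extensions.
We write $v|a$ for the initial segment of length $a$ of a word or string $v$.

\bfpar{The layers}
For a word $v$ and a string $\sigma\in\{0,1\}^a$ with $a\leq|v|$, define the window
\begin{equation*}
  W_{v,\sigma}=W_\emptyset[t_{v|1},\sigma_1]\cdots[t_{v|a},\sigma_a].
\end{equation*}
It depends on the first $\tau(v|a)$ digits of $y$.
For $\tau\geq\tau(v|a)$, let $\mathscr Z(v,\sigma,\tau)$ be the layer whose rectangles are obtained by fixing the first $\tau$ digits of $y$, and then the digits of $x$ up to the end of $W_{v,\sigma}$.
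Increasing $\tau$ or passing to a larger window refines the layer.

Let $\mathscr I$ be the set of all pairs $Z=(v,\sigma)$ such that
\begin{equation*}
  a=|\sigma|\in\{0,K,2K,\dots,D-K\}
  \qquad\text{and}\qquad
  |v|=a+K.
\end{equation*}
To $Z$ we assign the layer $\mathscr Z(v,\sigma,\bar\tau(v))$.
Different elements of $\mathscr I$ give layers without a common rectangle.
Indeed, such a rectangle determines the window, hence $\sigma$ and $|v|$, and it determines $\bar\tau(v)$, hence $v$.
We choose $m_N$, increasing in $N$, so that all these layers are contained in $\dint^{m_N}\times\dint^{m_N}$.

\bfpar{The colours}
Let $Z=(v,\sigma)\in\mathscr I$ and $a=|\sigma|$.
For $1\leq k\leq K$ we abbreviate $t_k=t_{v|(a+k)}$.
For $\omega\in\{0,1\}^k$, let $\xi^\omega$ be the array stored on side $\omega_k$ of the window $W_{v,\sigma\omega'}$, where $\omega'=\omega|(k-1)$.
Then $W_{v,\sigma\omega}$ is the subwindow at $t_k^{\omega_k}$ on that side.
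All the $t_k$ and $\xi^\omega$ are measurable with respect to the layer of $Z$.
We define
\begin{equation*}
  \kappa_Z=\big(\kappa(\xi^\omega):1\leq|\omega|\leq K\big).
\end{equation*}
Neither $\mathscr I$ nor the set $\Gamma$ of these lists of colours depends on $N$.
So, by carrying out the construction for every $N$, we turn each $Z\in\mathscr I$ into a coloured layer.
Our block basis on $\Omega_N$ is
\begin{equation}\label{eq:blocks}
  b^N_{Z,\gamma}=\one_{\{\kappa_Z=\gamma\}}\,r_Z,
  \qquad Z\in\mathscr I,\ \gamma\in\Gamma,
\end{equation}
where we allow some of the vectors to be zero.
Each of them is a sum of Haar functions over disjoint rectangles, so
\begin{equation}\label{eq:block-norms}
  \|b^N_{Z,\gamma}\|_{X_N}\leq1
  \qquad\text{and}\qquad
  \|b^N_{Z,\gamma}\|_{H^1(H^1)}=\|b^N_{Z,\gamma}\|_2^2.
\end{equation}
Since $|\mathscr I|\leq M(2M)^D$ and $|\Gamma|\leq L^{8L2^{K+1}}$, their number is
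\begin{equation}\label{eq:count}
  n=|\mathscr I|\,|\Gamma|\leq2^{2^{6K+14}}.
\end{equation}

\subsection{Two families of chains}\label{subsec:two-chains}\hfill

\noindent
Let $N'$ and $T$ be as in~\eqref{eq:T}.
Fix $Z=(v,\sigma)\in\mathscr I$ and put $a=|\sigma|$.
We define functions of $(z,w)\in\Omega\times\Omega'$.
For $z\in\Omega_N$ we use Lemma~\ref{lem:comb} with the depths $N$ and $N'$.

Put $s_k=0$ if $t_k(z)\leq t_k(w)$, and $s_k=1$ otherwise.
The purpose of the reflection $t\mapsto1-t$ is that in both cases
\begin{equation}\label{eq:order}
  t_k^{s_k}(z)\leq t_k^{s_k}(w).
\end{equation}
For $\omega\in\{0,1\}^k$ let $\chi_\omega$ be the indicator function of $\{(s_1,\dots,s_k)=\omega\}$, and let $\chi_\emptyset=1$.
For $1\leq k\leq K$ we define
\begin{align*}
  \alpha_k&=\sum_{|\omega|=k-1}\chi_\omega\max_{j\in\{0,1\}}\alpha\big(\xi^{\omega j}(z),\xi^{\omega j}(w),t_k^j(z)\big),\\
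  \beta_k&=\sum_{|\omega|=k}\chi_\omega\,\beta\big(\xi^\omega(z),\xi^\omega(w),t_k^{\omega_k}(z)\big),\\
  \pi_k&=\prod_{l<k}(1-\beta_l).
\end{align*}
These functions take the values $0$ and $1$, and they are $Z$--measurable in each variable.
Lemma~\ref{lem:comb}~(iv) shows that
\begin{equation}\label{eq:cover}
  e_Z\,(1-\alpha_k)(1-\beta_k)=0,\qquad 1\leq k\leq K.
\end{equation}

We record how they depend on $w$.
Let $1\leq l\leq|\omega|$.
On the set $\{\chi_\omega=1\}$, the function $\beta_l$ involves only those seeds of $\xi^{\omega|l}(w)$ which precede $t_l^{\omega_l}(z)$, by Lemma~\ref{lem:comb}~(ii).
By~\eqref{eq:order}, they precede $t_l^{\omega_l}(w)$.
By~\eqref{eq:window}, they are stored before the window $W_{v,\sigma(\omega|l)}$ of $w$, and that window contains $W_{v,\sigma\omega}$.
Therefore:
\begin{equation}\label{eq:dependence}
  \begin{gathered}
    \text{as functions of $w$, $\chi_\omega$ and $\chi_\omega\beta_l$, $l\leq|\omega|$, are measurable}\\
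    \text{with respect to the layer $\mathscr Z\big(v,\sigma\omega,\tau(v|(a+|\omega|))\big)$ of $\Omega'$.}
  \end{gathered}
\end{equation}

We now choose $Z$ at random.
Let $a\in\{0,K,\dots,D-K\}$, $\hat v\in\{1,\dots,M\}^D$ and $\hat\sigma\in\{0,1\}^D$ be independent and uniformly distributed, and put
\begin{equation}\label{eq:random}
  Z=\big(\hat v|(a+K),\,\hat\sigma|a\big).
\end{equation}
Note that $a$ takes $M$ values.
The expectation over this choice is denoted by $\cond_Z$.

\begin{lem}\label{lem:two-chains}
  For $1\leq k\leq K$ we have
  \begin{equation*}
    \cond_Z\big|\Lambda_Z(e_Z\pi_k\alpha_k)\big|\leq\frac{2^k\|T\|}{\sqrt M}
    \qquad\text{and}\qquad
    \cond_Z\big|\Lambda_Z(e_Z\pi_k\beta_k)\big|\leq\frac{2^{k+1}\|T\|}{\sqrt M}.
  \end{equation*}
\end{lem}

\begin{proof}
  \textbf{The first estimate: one window, fresh marks.}
  Fix $\omega\in\{0,1\}^{k-1}$.
  Fix also $a$, $\sigma=\hat\sigma|a$ and all letters of $\hat v$ except the one in place $a+k$.
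  Let $Z_i=(v_i,\sigma)$ be the index~\eqref{eq:random} obtained when this letter is $i$, and let $\varphi_i$ be the function $\chi_\omega\pi_k\alpha_k$ belonging to $Z_i$.
  The initial segment $u=v_i|(a+k-1)$ does not depend on $i$.
  We verify the chain conditions.

  All the layers $Z_i$ use the same window $W_{u,\sigma}$, and $\bar\tau(v_i)$ increases with $i$.
  This gives (C1).

  For (C2) we take $\mathscr Q=\mathscr Z(u,\sigma\omega,\tau(u))$, which is refined by $Z_1$.
  By~\eqref{eq:dependence}, the factor $\chi_\omega\pi_k$ is $\mathscr Q$--measurable in $w$.
  Where $\chi_\omega=1$, the factor $\alpha_k$ depends on $w$ only through the two arrays stored in $W_{u,\sigma\omega}$, and these are $\mathscr Q$--measurable too.

  For (C3), fix $w$ and a rectangle of $Z_{i-1}$ in $\Omega$.
  The arrays $\xi^{\omega0}(z)$ and $\xi^{\omega1}(z)$ are constant on it.
  The mark $t_k$ of $Z_i$ belongs to the word $ui$, which comes after $v_{i-1}$ and all its extensions.
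  So this mark is uniformly distributed on the rectangle.
  By Lemma~\ref{lem:comb}~(i), applied to both sides $j=0,1$, the mean of $\varphi_i(\cdot,w)$ is at most $1/M$.

  Theorem~\ref{thm:chain} bounds the average of $|\Lambda_{Z_i}(e_{Z_i}\varphi_i)|$ over $i$ by $2\|T\|/\sqrt M$.
  Averaging over the data that we fixed and summing over the $2^{k-1}$ strings $\omega$ gives the first estimate.

  \smallskip\noindent
  \textbf{The second estimate: nested windows, fresh seeds.}
  Put $\omega(a)=(\hat\sigma_{a+1},\dots,\hat\sigma_{a+k})$.
  Given $Z$, this string is uniformly distributed in $\{0,1\}^k$.
  Hence
  \begin{equation}\label{eq:split}
    \cond_Z\big|\Lambda_Z(e_Z\pi_k\beta_k)\big|
    \leq2^k\cond_{a,\hat v,\hat\sigma}\big|\Lambda_Z(e_Z\chi_{\omega(a)}\pi_k\beta_k)\big|.
  \end{equation}
  Now fix $\hat v$ and $\hat\sigma$.
  Let $Z_i$ be the index~\eqref{eq:random} for $a=D-iK$, where $1\leq i\leq M$, and let $\varphi_i$ be the function $\chi_{\omega(a)}\pi_k\beta_k$ belonging to $Z_i$.

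  As $i$ increases, the window $W_{\hat v,\hat\sigma|a}$ grows and $\bar\tau(\hat v|(a+K))$ does not decrease.
  This gives (C1).

  For (C2) we take $\mathscr Q=\mathscr Z(\hat v,\hat\sigma,\tau(\hat v))$, which is refined by $Z_1$.
  The layer in~\eqref{eq:dependence} is now $\mathscr Z\big(\hat v,\hat\sigma|(a+k),\tau(\hat v|(a+k))\big)$.
  The layer $\mathscr Q$ fixes at least as many digits of $y$.
  It uses a window contained in $W_{\hat v,\hat\sigma|(a+k)}$, so it fixes all digits of $x$ stored before the latter window.
  As we saw in the derivation of~\eqref{eq:dependence}, these are the only digits of $x$ on which $\varphi_i(z,\cdot)$ depends.
  Hence $\varphi_i(z,\cdot)$ is $\mathscr Q$--measurable.

  For (C3), let $i\geq2$, $a=D-iK$ and $\omega=\omega(a)$.
  Fix $w$ and a rectangle of $Z_{i-1}$ in $\Omega$.
  The marks $t_{\hat v|l}$ with $l\leq a+K$ are constant on this rectangle.
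  The window of $Z_{i-1}$ is $W_{\hat v,\hat\sigma|(a+K)}$, and it is contained in $W_{\hat v,\hat\sigma|(a+k)}$.
  By~\eqref{eq:window}, the seeds of $\xi^\omega(z)$ which precede $t_k^{\omega_k}(z)$ are constant on the rectangle, while the other seeds of $\xi^\omega(z)$ are independent and uniformly distributed on it.
  Since $\varphi_i\leq\beta(\xi^\omega(z),\xi^\omega(w),t_k^{\omega_k}(z))$, Lemma~\ref{lem:comb}~(iii) gives (C3).

  By Theorem~\ref{thm:chain}, the expectation on the right hand side of~\eqref{eq:split} is at most $2\|T\|/\sqrt M$.
\end{proof}

\subsection{Local non--factorization}\label{subsec:local}\hfill

\noindent
We enumerate the vectors~\eqref{eq:blocks} as $b_1^N,\dots,b_n^N$, in the same way for all $N$.
The hypothesis of the next theorem is a large diagonal condition in the sense of~\cite{lechner}, taken between different block bases.

\begin{thm}\label{thm:local}
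  Let $N'\in\mathbb N$ and $\delta>0$.
  Suppose that $T:\big(\sum_{N\neq N'}X_N\big)_\infty\to X_{N'}$ satisfies
  \begin{equation}\label{eq:large}
    \re\big\langle T\big((b_i^N)_{N\neq N'}\big),b_i^{N'}\big\rangle\geq\delta\,\|b_i^{N'}\|_2^2,
    \qquad1\leq i\leq n.
  \end{equation}
  Then $\|T\|\geq\delta K/2$.
\end{thm}

\begin{proof}
  Let $Z\in\mathscr I$.
  Splitting the integral~\eqref{eq:Lambda} according to the colour of $w$, we obtain
  \begin{equation*}
    \Lambda_Z(e_Z)=\sum_{\gamma\in\Gamma}\big\langle T\big((b_{Z,\gamma}^N)_{N\neq N'}\big),b_{Z,\gamma}^{N'}\big\rangle.
  \end{equation*}
  Since $\sum_\gamma\|b^{N'}_{Z,\gamma}\|_2^2=1$, the hypothesis gives $|\Lambda_Z(e_Z)|\geq\delta$.

  For each $k$ we have $1=\pi_k(1-\alpha_k)+\pi_k\alpha_k+\sum_{l<k}\pi_l\beta_l$.
  Summing over $k$ yields
  \begin{equation}\label{eq:decomposition}
    K=G+\sum_{k=1}^K\pi_k\alpha_k+\sum_{k=1}^K(K-k)\pi_k\beta_k,
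    \qquad\text{where}\quad
    G=\sum_{k=1}^K\pi_k(1-\alpha_k).
  \end{equation}
  Suppose that $e_Z(z,w)=1$ and that the $k$th term of $G$ is not zero at $(z,w)$.
  Then $\alpha_k=0$, so $\beta_k=1$ by~\eqref{eq:cover}, and all later terms of $G$ vanish.
  Hence $0\leq e_ZG\leq1$, and $|\Lambda_Z(e_ZG)|\leq\|T\|$ by~\eqref{eq:Lambda-bound}.

  We multiply~\eqref{eq:decomposition} by $e_Z$, apply $\Lambda_Z$ and average over $Z$.
  Lemma~\ref{lem:two-chains} and $\sqrt M=4^{K+1}$ give
  \begin{equation*}
    \delta K\leq\|T\|\Big(1+\frac{2^{K+1}+K2^{K+2}}{\sqrt M}\Big)
    =\|T\|\Big(1+\frac{2K+1}{2^{K+1}}\Big)\leq2\|T\|.\qedhere
  \end{equation*}
\end{proof}

\section{Sums of finite dimensional Banach spaces}\label{sec:sums}

\noindent
We now glue the block bases of Section~\ref{sec:local} together and prove the main results.
We end with two remarks on the scope of the method.

\subsection{Proof of the main result Theorem~\ref{thm:bap}}\hfill

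\begin{proof}
  Given $\lambda\geq1$, let $K=\lfloor4\lambda\rfloor+1$, and let $X_N$ and $b_i^N$ be as in Section~\ref{sec:local}.
  The space $Y=\big(\sum_NX_N\big)_\infty$ is isometric to a $1$--complemented subspace of $X$.
  We define
  \begin{equation*}
    g_i=(b_i^N)_{N\in\mathbb N}\in Y,\qquad1\leq i\leq n.
  \end{equation*}
  By~\eqref{eq:block-norms} these vectors lie in the unit ball, and~\eqref{eq:count} gives the bound on $n$.
  Let $T$ satisfy~\eqref{eq:fix}.
  After restricting $T$ to $Y$ and composing it with the projection onto $Y$, we may assume that $T$ acts on $Y$.

  Fix $N'$, and let $y_i\in Y$ be the vector whose $N'$th coordinate is $b_i^{N'}$ and whose other coordinates are zero.
  We claim that $\|Ty_i\|>1/4$ for some $i$.
  Otherwise $\|T(g_i-y_i)-g_i\|\leq1/2$ for all $i$.
  Let $T'$ be the restriction of $T$ to $\big(\sum_{N\neq N'}X_N\big)_\infty$, followed by the projection onto $X_{N'}$.
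  Then
  \begin{equation*}
    \big\|T'\big((b_i^N)_{N\neq N'}\big)-b_i^{N'}\big\|_{X_{N'}}\leq\tfrac12,\qquad1\leq i\leq n.
  \end{equation*}
  By~\eqref{eq:block-norms}, the operator $T'$ satisfies~\eqref{eq:large} with $\delta=1/2$.
  Theorem~\ref{thm:local} gives $\lambda\geq\|T'\|\geq K/4$, contrary to the choice of $K$.
  This proves the claim.

  Thus for every $N$ there is a vector $y^N\in Y$, supported in the $N$th coordinate, with $\|y^N\|\leq1$ and $\|Ty^N\|>1/4$.
  Define $U:\ell^\infty\to Y$ by letting $U(a)$ have the same $N$th coordinate as $a_Ny^N$.
  The operator $TU$ does not map the unit vector basis of $c_0$ to a norm null sequence.
  Weakly compact operators on $c_0$ are compact, so $TU$ is not weakly compact.
  By Rosenthal's theorem, $TU$ is an isomorphism on a subspace $E$ isomorphic to $\ell^\infty$.
  Hence $T$ is an isomorphism on $U(E)$, which is isomorphic to $\ell^\infty$ as well.
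\end{proof}

\subsection{Proof of the main result Theorem~\ref{thm:uap}}\hfill

\begin{proof}
  If $H^1(H^1)$ had the UAP, then so would $\bmo(\bmo)$, contrary to Theorem~\ref{thm:bap}.

  Suppose that $\big(\sum_mH^1_m(H^1_m)\big)_r$ has the UAP.
  Then its summands have the UAP with a common constant $\lambda$ and a common function $k$.
  Let $E\subset H^1(H^1)$ be $n$--dimensional, let $\Pi$ be a projection onto $E$, and let $P_m$ be the basis projection onto $H^1_m(H^1_m)$.
  Choose $m$ with $\|\Pi-P_m\Pi\|\leq1$.
  Let $S$ be an operator on $H^1_m(H^1_m)$ of norm at most $\lambda$ and rank at most $\max_{j\leq n}k(j)$ which fixes $P_m(E)$ pointwise.
  Then $SP_m+\Pi-P_m\Pi$ fixes $E$ pointwise, its norm is at most $\lambda+1$, and its rank is bounded in terms of $n$.
  So $H^1(H^1)$ would have the UAP, which we have excluded.

  Finally, let $d\geq2$.
  By Maurey's isomorphism, $H^1(\mathbb T^d)$ has a complemented subspace isomorphic to $H^1(H^1)$, namely the functions of the first two variables.
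  In turn, $H^1(\mathbb T^d)$ is complemented in the real variable product Hardy space on $\mathbb T^d$ by the product of the $d$ Riesz projections.
  The dual of the latter space is product $\bmo$.
  So $H^1(\mathbb T^d)$ fails the UAP, and both dual spaces have a complemented subspace isomorphic to $\bmo(\bmo)$.
\end{proof}

\begin{rem}\label{rem:rect}
  Theorem~\ref{thm:bap} also holds for dyadic rectangular $\bmo$, the space of Haar series with
  \begin{equation*}
    \|g\|_{\mathrm{rect}}=\sup_Q\Big(\frac1{|Q|}\sum_{R\subset Q}|g_R|^2|R|\Big)^{1/2}<\infty,
  \end{equation*}
  where $Q$ runs through the dyadic rectangles.
  Indeed, $\|g\|_{\mathrm{rect}}\leq\|g\|_{\bmo(\bmo)}$, so the upper bounds for the vectors to which $T$ is applied remain valid.
  The norm of the target space was used only through $|g_R|\leq\|g\|$ and $|\langle g,u_Q\rangle|\leq\sqrt M\,|Q|\,\|g\|$, and both hold for $\|\cdot\|_{\mathrm{rect}}$.
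  Moreover, disjoint squares again carry a $1$--complemented $\ell^\infty$ sum.
\end{rem}

\begin{rem}\label{rem:ap}
  For fixed $K$, let $B_K$ be the $1$--complemented subspace of $Y$ consisting of the vectors whose Haar coefficients vanish outside the layers $Z\in\mathscr I$.
  It contains $g_1,\dots,g_n$, so it fails the BAP with any constant $\lambda<K/4$.
  On the other hand, $\mathscr I$ does not depend on $N$, so~\eqref{eq:layer} shows that $B_K$ is isomorphic to $\ell^\infty$.
  Hence $\big(\sum_KB_K\big)_2$ is a dual Banach lattice which has the approximation property and fails the BAP, compare~\cite{ma}.
  This also shows why our argument cannot decide whether $\bmo(\bmo)$ has the approximation property.
  We leave that question open, as well as the question whether $H^1(H^s)$ and $H^s(H^1)$ have the UAP for $1<s<\infty$.
\end{rem}

\end{document}
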